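# Tame topology of moduli spaces of pseudoholomorphic curves

Claude

*Autonomous unpublished manuscript*

**Abstract.** For a real-analytic tame almost complex structure, with real-analytic Lagrangian boundary conditions, we prove that the Gromov-compactified moduli space is definable in an o-minimal structure. It is therefore a finite simplicial complex, and only finitely many topological types occur in a compact analytic family. Neither integrability nor transversality is assumed. The proof continues the gluing construction to complex neck lengths and shows that the resulting functions generate an o-minimal structure. This structure also defines the transition maps of all hyperbolic planar saddles, including resonant ones.

## 1. Introduction

Let $(X,\omega)$ be a compact symplectic manifold and $L$ a compact, possibly empty, Lagrangian. Let $J_b$ be a family of $\omega$-tame almost complex structures, with $b$ in a closed ball $P$, possibly a point. Fix a homology class and a topological type of marked Riemann surface, closed or bordered, of any genus. As in [FOOO], we assume that every boundary circle carries a marked point.

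Let $\overline{\mathcal M}_b$ be the moduli space of stable $J_b$-holomorphic maps, and put $\overline{\mathcal M}=\bigcup_b\{b\}\times\overline{\mathcal M}_b$. This is compact and Hausdorff in the Gromov topology [FO, Liu]. What kind of space is it?

**Previous results.** Fukaya, Oh, Ohta and Ono [FOOO] prove exponential decay of the derivatives of the gluing map in the neck length $T$. They deduce that $\overline{\mathcal M}$ is locally a finite quotient of the zero set of a map smooth in $1/T$. Related smoothness results appear in [HWZ, LS, S], and Joyce [J] and Pardon [P] propose a logarithmic smooth framework. These results do not control the topology of the moduli space itself, since every closed set is the zero set of a smooth function.

For closed curves in a projective manifold, the moduli space is projective [FP], hence triangulable. For real-analytic $J$, the implicit function theorem gives analytic charts away from nodal curves. That does not stop components from accumulating at a nodal curve, and gluing is not analytic (see §7). To my knowledge, even finiteness of the number of components was unknown for non-integrable analytic $J$.

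**New results.** An expansion of the real field is *o-minimal* if every definable subset of $\mathbb R$ is a finite union of points and intervals [vdD]. We use the structure $\mathbb R_{\mathcal D}$ defined below.

**Theorem A.** *Suppose that $X$, $L$ and the family $J_b$ are real analytic. Then $\overline{\mathcal M}$ is homeomorphic to a compact set definable in the o-minimal structure $\mathbb R_{\mathcal D}$. The projection to $P$, the evaluation maps, and the strata given by the topological type of the domain are definable.*

The form $\omega$ need not be analytic, and analytic structures $J$ are dense among tame ones. The triangulation, trivialization, curve selection and frontier theorems of [vdD] give the following.

**Corollary.**

1. *Each $\overline{\mathcal M}_b$ is a finite simplicial complex in which the strata are unions of open simplices. In particular, the space $\mathcal M_b$ of maps with smooth domain has finitely many components and finitely generated homology.*
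2. *The ball $P$ splits into finitely many cells over which $\overline{\mathcal M}\to P$ is topologically trivial, compatibly with the strata. In particular, the number of isolated curves is bounded independently of $b$.*
3. *Every nodal map in the closure of $\mathcal M_b$ is the endpoint of a path in $\mathcal M_b$. If $\mathcal M_b\neq\emptyset$, the set of these nodal maps has smaller dimension than $\mathcal M_b$.*

To define $\mathbb R_{\mathcal D}$, put $S_K=\{T\in\mathbb C:\operatorname{Re}T>K|T|^{1/2}\}$. A *Dulac germ* in $(T_1,\dots,T_k;z_1,\dots,z_m)$ is a bounded holomorphic function on some $S_K^k\times\{|z|<1/K\}$, real at real points, with the following property. For every $j$ and $N$, after increasing $K$,
$$f=\sum_{\alpha,\gamma}T_j^\gamma e^{-\alpha T_j}f_{\alpha\gamma}+O(e^{-N\operatorname{Re}T_j}).\tag{1}$$
The sum is finite, $\gamma\in\mathbb N$, either $\alpha>0$ or $\alpha=\gamma=0$, and the $f_{\alpha\gamma}$ are Dulac germs in the other variables. Dulac germs form a ring, closed under differentiation by Cauchy's estimate.

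A *Dulac function* on $[R,\infty)^k\times[-\epsilon,\epsilon]^m$ is a function that agrees with a Dulac germ near each point of $[R,\infty]^k\times[-\epsilon,\epsilon]^m$. The finite coordinates, translated, serve as the variables $z$. Let $\mathbb R_{\mathcal D}$ be the real field expanded by all Dulac functions. It defines $\exp$ and all restricted analytic functions.

**Theorem B.** *The structure $\mathbb R_{\mathcal D}$ is o-minimal.*

In a logarithmic chart, the transition map of a real-analytic hyperbolic saddle is an affine function plus a Dulac germ [IY, §24]. So Theorem B covers the germs of all these maps. Kaiser, Rolin and Speissegger [KRS] proved o-minimality for non-resonant saddles, and [GKS] constructs a one-variable Hardy field allowing logarithms.

**Credit for methods.** Our use of the Phragmén–Lindelöf principle follows Ilyashenko. The order reduction in §3 is the Tschirnhaus argument of resolution of singularities, as in [RSW]. The plan of sorting a bad sequence into free and dependent scales, then eliminating bounded variables, appears in the recent preprint [O] for passage maps of planar vector fields. We use no result of [O].

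Sections 2–3 prove Theorem B, and §§4–6 prove Theorem A.

## 2. Towers and quasi-analyticity

We define a *tower* $\mathcal C=\mathcal C_r$ of height $r$ recursively, together with domains $D_K$ for large $K$ and a ring $\mathcal F(\mathcal C)$. Functions are germs along the $D_K$, holomorphic and real at real points. A sequence *escapes* if it eventually lies in every $D_K$. The symbols $O$ and $o$ refer to all escaping sequences.

A tower of height $0$ is $\mathbb C^m$, with *small variables* $z$, domains $D_K=\{|z|<1/K\}$, and $\mathcal F=\mathbb R\{z\}$. Put $\ell_0=1$. Given levels $\ell_1,\ell_2,\dots$, write $x_i=\operatorname{Re}\ell_i$. A *monomial* is $e^{\beta\cdot\ell}=\exp\sum_{i\ge1}\beta_i\ell_i$ with $\beta$ real. Monomials are ordered lexicographically, highest level first.

To obtain $\mathcal C_r$ from $\mathcal C_{r-1}$, add a level $\ell_r$ of one of two kinds.

* A *free* level is a new independent complex coordinate.
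* A *tied* level is an element $\mathfrak m_r(c_r+o(1))$ of $\mathcal F(\mathcal C_{r-1})$. Here $c_r>0$, and the monomial $\mathfrak m_r$ exceeds $1$ and the monomials of all earlier tied levels.

Consider the points over $D_K(\mathcal C_{r-1})$ at which
$$x_r>Kx_{r-1},\qquad x_r>K|\ell_r|^{1/2}.$$
Let $D_K(\mathcal C_r)$ be the union of the components of this set that contain real points. A germ $f$ belongs to $\mathcal F(\mathcal C_r)$ if for every $N$ it has a finite expansion
$$f=\sum_{\alpha\in\mathbb R} f_\alpha e^{-\alpha\ell_r}+O(e^{-Nx_r}),\qquad f_\alpha\in\mathcal F(\mathcal C_{r-1}).\tag{2}$$
Each element of this ring is $O(e^{Mx_r})$ for some $M$. A germ that can be approximated to every order $e^{-Nx_r}$ by elements of the ring belongs to it.

A quantity is *$x_i$-flat* if it is $O(e^{-Nx_i})$ for all $N$; for $i=0$ the term means $o(1)$. It is *negligible* if it is $O(e^{-\epsilon x_1})$ for some $\epsilon>0$; in height $0$ this means zero.

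Put $\rho_k=\ell_k/\ell_{k-1}$. For a tied level $i$, let $i^-$ be the previous tied level, or $0$ with $\mathfrak m_0=1$. Write $\mathfrak m_i/\mathfrak m_{i^-}=e^{\beta\cdot\ell}$. Then
$$\rho_i=U\,e^{\beta\cdot\ell}\Big/\prod_{i^-<k<i}\rho_k,\tag{3}$$
where $U$ is a quotient of two elements of $\mathcal F(\mathcal C_{i-1})$ with positive limits. The highest index $j$ with $\beta_j\ne0$ satisfies $1\le j<i$ and $\beta_j>0$.

**Lemma 1.** *(a) A real sequence escapes if $z\to0$ and the ratios $\rho_k$ at all free levels have a common value $\tau\to\infty$.*

*(b) Each $D_K$ has a component containing $D_{K'}$ for large $K'$.*

*Proof.* (a) Induct on the level. In (3), the numerator is at least $e^{c\tau}$ and the denominator is at most $\tau^r$.

(b) Take a real escaping sequence. Replace each free ratio $\rho_k$ by $\min(\rho_k,\tau)$, where $\tau\to\infty$ is arbitrary. The new sequence escapes, again by induction and (3). Indeed, if no ratio of index at most $j$ changes, then $e^{\beta\cdot\ell}$ is unchanged and the denominator does not increase. Otherwise $\ell_j\ge\tau$, and the estimate in (a) applies.

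So far terms of the sequence can be moved within $D_K$ until all free ratios are equal. By (a) we can then contract $z$ to $0$, and we arrive on one connected ray. Finally, every point of $D_{K'}$ is joined in $D_{K'}$ to a real point. ∎

**Lemma 2.** *Let $r\ge1$. If $p_n$ escapes and $q_n-p_n$ is $x_{r-1}$-flat, then $q_n$ escapes and $\ell_i(q_n)-\ell_i(p_n)\to0$ for all $i$. If a germ is $O(e^{-Nx_r})$, its derivatives are $O(e^{-N'x_r})$ for every $N'<N$. The ring $\mathcal F(\mathcal C_r)$ is closed under differentiation in the small variables and free levels.*

*Proof.* Induct on $r$. The segments from $p_n$ to $q_n$ escape uniformly in $\mathcal C_{r-1}$, and $d\ell_r=O(e^{Mx_{r-1}})$ on them. This gives the first assertion. Cauchy's estimate on balls of radius $e^{-\epsilon x_r}$ gives the second. So (2) can be differentiated termwise, and the derivatives of $\ell_r$ lie in $\mathcal F(\mathcal C_{r-1})$. ∎

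**Proposition 3.** *Let $f\in\mathcal F(\mathcal C_r)$.*

*(a) If $r\ge1$ and $f$ is $x_r$-flat, then $f=0$.*

*(b) If $f\ne0$, then $f=\mathfrak m\,(c(z)+\text{negligible})$, with $\mathfrak m$ a monomial and $0\ne c\in\mathbb R\{z\}$. For a monomial $\mathfrak n$, we have $f=O(\mathfrak n)$ exactly when $\mathfrak m\le\mathfrak n$. We have $f=o(\mathfrak n)$ exactly when $\mathfrak m<\mathfrak n$, or $\mathfrak m=\mathfrak n$ and $c(0)=0$. In particular, adding levels does not affect whether these estimates hold.*

*(c) If $r\ge1$ and $f=O(e^{Mx_{r-1}})$, there is a truncation $\bar f\in\mathcal F(\mathcal C_{r-1})$ with $f-\bar f=O(e^{-\epsilon x_r})$. A bounded $f$ has bounded successive truncations $f^{(j)}\in\mathcal F(\mathcal C_j)$. For $j<r$, the difference $f-f^{(j)}$ and its derivatives are $O(e^{-\epsilon x_{j+1}})$. In particular, the derivatives of a bounded $f$ are bounded.*

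*Proof.* Induct on $r$, and first assume (a). If $f\neq0$, some expansion (2) has a nonzero term with $\alpha<N$. For the least such $\alpha$,
$$f=e^{-\alpha\ell_r}\big(f_\alpha+O(e^{-\epsilon x_r})\big).$$
Applying (b) to $f_\alpha$ gives the leading term of $f$. The criteria in (b) follow because, by Lemma 1(a), we may let $z\to0$ arbitrarily slowly while avoiding the zeros of $c$. In (c) we must have $\alpha\ge0$, and we take $\bar f=f_0$ or $0$. Lemma 2, applied to each $f^{(i)}-f^{(i-1)}$ on $\mathcal C_i$, gives the derivative bounds.

We now prove (a). Let $\Gamma(w)$ be the curve on which $z=0$ and every free ratio equals $e^w$. Fix $K$ so large that $f$ is bounded on $D_K$ and the estimates for the factors $U$ used below hold there. Let $W$ be the set of $w$ with large real part such that $\Gamma$ maps the vertical segment from $\operatorname{Re}w$ to $w$ into $D_K$.

On $W$ put $q_i=\log\ell_i-\log\ell_{i-1}$, with principal logarithms, so that $|\operatorname{Im}q_i|<\pi$. A prime denotes $d/dw$. We claim that, uniformly on $W$ as $\operatorname{Re}w\to\infty$,
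$$\operatorname{Re}q_i\to\infty,\qquad \arg q_i'\to0,\qquad 1\le|q_i'|\le(\operatorname{Re}q_i)^3.\tag{4}$$

At a free level $q_i=w$, so (4) holds. Suppose that $i$ is tied and (4) holds below $i$. For $k<i$, the number $\operatorname{Im}q_k$ has the sign of $\operatorname{Im}w$. Hence $|\arg\ell_k|$ is nondecreasing in $k$, and it is less than $\pi/2$. Also $\ell_{k-1}=o(\ell_k)$ and $\ell_k'=\ell_k\sum_{h\le k}q_h'$. Therefore
$$\operatorname{Im}\ell_{k-1}=o(\operatorname{Im}\ell_k),\qquad \ell_{k-1}'=o(\ell_k'),\qquad |\ell_k|\le|\ell_k'|\le|\ell_k|^2.$$

By (3), $q_i=\beta\cdot\ell-nw+\log U$ for an integer $n$. Taking imaginary parts shows that $\operatorname{Im}\ell_j$ is bounded, so $\arg\ell_j\to0$. By (c) in lower height, $\partial\log U/\partial\ell_k=O(e^{-\epsilon x_k})$ for free $k$. Since $|\ell_k'|\le x_k^4$, we get $(\log U)'\to0$. Thus $q_i\sim\beta_j\ell_j$ and $q_i'\sim\beta_j\ell_j'$, which proves (4).

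Now put
$$s_i=\ell_i-2K\ell_{i-1}-4K\ell_i^{1/2}.$$
By (4), $s_i\sim\ell_i$ and $(\log s_i)'=\sum_{k\le i}q_k'+o(1)$. So along an upward vertical segment in $W$ we have
$$0\le\arg s_1\le\dots\le\arg s_r,$$
and $\arg s_r$ increases at rate at least $1/2$. While $\arg s_r\le\pi/2$, every $\operatorname{Re}s_i$ is nonnegative. This gives $x_i\ge2Kx_{i-1}$ and $x_i\ge2K|\ell_i|^{1/2}$, so $\Gamma$ cannot leave $D_K$. The segment therefore continues until $\arg s_r=\pi/2$. The same holds downwards.

Each set $\{\arg s_r=\theta\}$, $|\theta|<\pi/2$, is thus a graph over a fixed real half-line. Along it, $|s_r|$ increases strictly to infinity, because $s_r'\neq0$. Consequently $s_r$ maps a subregion of $W$ biholomorphically onto a right half-plane.

In this coordinate, $f\circ\Gamma$ is bounded and decays faster than every exponential on the real axis. By Phragmén–Lindelöf it vanishes. The same applies to every derivative of $f$, by Lemma 2. By analyticity they all vanish on one fixed ray of $\Gamma$, and Lemma 1(b) gives $f=0$. ∎

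## 3. Uniformization and the proof of Theorem B

A *morphism* $\Phi:\mathcal C'\to\mathcal C$ consists of

* an increasing injection $i\mapsto i^*$ from the levels of $\mathcal C$ to those of $\mathcal C'$, preserving their kinds, and
* functions $\phi_1,\dots,\phi_m\in\mathcal F(\mathcal C')$ that are $o(1)$.

The map is given by $z=\phi$ and $\ell_i=\ell'_{i^*}$ for free $i$. We require, successively for each tied $i$, that $\ell_i\circ\Phi-\ell'_{i^*}=o(1)$. Then $\Phi$ takes escaping sequences to escaping sequences. (In this section primes do not denote derivatives.)

**Lemma 4.** *Pullback by a morphism takes $\mathcal F(\mathcal C)$ into $\mathcal F(\mathcal C')$.*

*Proof.* Induct on the height $r'$ of $\mathcal C'$, the case $r'=0$ being clear.

Suppose first that $r'$ is not of the form $i^*$. The truncations $\bar\phi$ define a morphism $\bar\Phi:\mathcal C'_{r'-1}\to\mathcal C$. We check this one tied level at a time. The function $\ell_i\circ\bar\Phi-\ell'_{i^*}$ lies in $\mathcal F(\mathcal C'_{r'-1})$ by induction. It is $o(1)$ on $\mathcal C'$ by Lemma 2, hence on $\mathcal C'_{r'-1}$ by Proposition 3(b). Taylor's formula now gives
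$$f\circ\Phi=\sum_{|\gamma|<N}\frac{(\partial_z^\gamma f)\circ\bar\Phi}{\gamma!}(\phi-\bar\phi)^\gamma+O\big(e^{Mx'_{r'-1}-N\epsilon x'_{r'}}\big).$$
The sum lies in $\mathcal F(\mathcal C')$ by induction, so $f\circ\Phi$ does too.

Suppose next that $r'=r^*$. Write $\ell_r\circ\Phi=\ell'_{r'}+h$. The first case, with target $\mathcal C_{r-1}$, shows that $h$ and all $f_\alpha\circ\Phi$ lie in $\mathcal F(\mathcal C')$. With a target of height $0$, it shows the same for $e^{-\alpha h}$. Now pull back (2). ∎

In particular, morphisms compose. Call $f$ *normal* if $f=\mathfrak m(c+o(1))$ with $c$ a nonzero constant. Normal elements stay normal under pullback, and they are invertible by Lemma 4.

A *modification* is a morphism whose level map hits the top level and every tied level of $\mathcal C'$. We use two constructions.

*Base change.* Let $\mathcal B\to\mathcal C_j$ be a morphism whose level map hits every tied level. Pulling back the levels $j+1,\dots,r$ one at a time extends it to a morphism to $\mathcal C$. A modification extends to a modification. In that case an escaping sequence of $\mathcal C$ lifts whenever its projection to $\mathcal C_j$ does. Base change also lets us change $z$ linearly, add an unused small variable, or insert an unused free level below the top.

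*Perturbation.* Adding to $\phi_1$ an element of $\mathcal F(\mathcal C')$ that is flat with respect to $x_{r-1}\circ\Phi$ turns a modification into another one. This follows from Lemma 2.

**Proposition 5.** *Let $\mathcal C$ have height $r\ge1$ and $m$ small variables. Let $a$ be a real escaping sequence, $f\in\mathcal F(\mathcal C)$ and $N>0$. There is a modification with at most $m$ small variables such that a subsequence of $a$ has a real escaping lift, and $f$ becomes normal or $O(e^{-Nx_r})$.*

Both alternatives persist under further modification, so the statement extends to finitely many functions.

*Proof.* We pass to subsequences freely. Assume $f\ne0$. Dividing by a monomial and changing $N$, assume $f=c(z)+\text{negligible}$. We induct on $m$, and for fixed $m$ on the order $\nu$ of $c$ at $0$. If $\nu=0$, in particular if $m=0$, then $f$ is normal. Otherwise change $z$ linearly so that $c(z_1,0)$ has order $\nu$. Write $\partial=\partial/\partial z_1$ and $f^{(r)}=f$.

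*Step 1: a hypersurface.* For each $j$ we construct a modification $\mathcal H_j\to\mathcal C_j$ on which $\partial^{\nu-1}f^{(j)}=0$. It has small variables $z_2,\dots,z_m$ and the same free coordinates as $\mathcal C_j$, and it is given by $z_1=\psi_j$.

The implicit function theorem gives $\psi_0$. Let $\mathcal H_j$ be the base change of $\mathcal H_{j-1}$. At $z_1=\psi_{j-1}$, the function $\partial^{\nu-1}f^{(j)}$ is $O(e^{-\epsilon x_j})$. Its first $z_1$-derivative tends to a nonzero constant and its second is bounded. Newton's iteration therefore converges uniformly and quadratically to a solution
$$\psi_j=\psi_{j-1}+O(e^{-\epsilon x_j}).$$
The iterates lie in $\mathcal F(\mathcal H_j)$ by Lemma 4. They approximate $\psi_j$ to every order, so $\psi_j\in\mathcal F(\mathcal H_j)$.

*Step 2: the distance to the hypersurface.* Let $y$ be the sequence $a$ with $z_1$ forgotten, and put $d_j=z_1(a)-\psi_j(y)$. Then $d_0\to0$. If $d_{j-1}$ is $x_{j-1}$-flat, Lemma 2 shows that $y$ escapes in $\mathcal H_j$, with the same levels as $a$ up to $o(1)$. So $d_j$ is defined and $x_{j-1}$-flat.

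We may assume that $-\log|d_j|/x_j$ converges in $[0,\infty]$. Stop at the first $j\ge1$ for which the limit is finite.

If there is no such $j$, then $d_r$ is $x_r$-flat. By induction on $m$, modify $\mathcal H_r$ so that $f|_{\mathcal H_r}$ is normal or $O(e^{-Nx_r})$. Add a small variable $\zeta$ and put $z_1=\psi_r+e^{-(N+1)\ell_r}\zeta$. The sequence lifts, and $f=f|_{\mathcal H_r}+O(e^{-(N+1)x_r})$. This settles that case.

Otherwise, successively subtract from $-\log|d_j|$ multiples of levels of the same order of magnitude. We obtain
$$-\log|d_j|=\beta\cdot\ell(y)+e.$$
Here either $e$ converges, or $|e|\to\infty$ has an order of magnitude below $\ell_j$ and different from every level.

In the second case, insert $|e|$ as a new free level of $\mathcal H_j$. Then $d_j$ is the value of a signed monomial. This monomial is $x_{j-1}$-flat along the sequence, hence on the tower. Add it to $\psi_j$ and base change to $\mathcal C$. The sequence lifts to a modification with $m-1$ small variables, and induction on $m$ finishes the proof.

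*Step 3: the order drops.* In the remaining case $d_j/\mathfrak n\to c_0\ne0$, where $\mathfrak n=e^{-\beta\cdot\ell}$ and $\beta_j>0$. Put
$$g_k=\frac1{k!}\,\partial^kf^{(j)}\big|_{\mathcal H_j},\qquad 0\le k\le\nu.$$
Then $g_{\nu-1}=0$, and $g_\nu$ has a nonzero limit. By induction on $m$, modify $\mathcal H_j$ so that each $g_k\mathfrak n^k$ is normal or $O(\mathfrak n^{\nu+1})$. Add a small variable $\zeta$, put $z_1=\psi_j+\mathfrak n(c_0+\zeta)$, and base change to $\mathcal C$. The sequence lifts. Taylor's formula and Proposition 3(c) give
$$f=\sum_{k\le\nu}g_k\mathfrak n^k(c_0+\zeta)^k+O(\mathfrak n^{\nu+1}).$$

Let $\mathfrak m$ be the largest leading monomial of the $g_k\mathfrak n^k$. It is at least that of $\mathfrak n^\nu$, so the terms attaining it are normal. Hence
$$f/\mathfrak m=\sum_{k\in I}u_k(z')(c_0+\zeta)^k+\text{negligible}.$$
Here $z'$ denotes the other small variables, $u_k(0)\neq0$, and $I$ is a nonempty subset of $\{0,\dots,\nu\}\setminus\{\nu-1\}$.

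The polynomial $\sum_{k\in I}u_k(0)Y^k$ is not a multiple of $(Y-c_0)^\nu$, because it has no term of degree $\nu-1$. So the new leading coefficient has order less than $\nu$. Induction on $\nu$ completes the proof. ∎

**Proposition 6.** *A system $G$ of $k+m$ Dulac germs in $k+m$ variables has no sequence of distinct nonsingular real zeros with all $T_j\to\infty$ and $z\to0$.*

*Proof.* For $k=0$ this is the local finiteness of the components of an analytic set. Let $k\ge1$, and suppose $a$ is such a sequence.

By the subtraction used in Step 2, write each $T_j$ as a linear combination of sequences $1\ll\lambda_1\ll\lambda_2\ll\cdots$ plus a convergent sequence. Enlarge this list to $1\ll\ell_1\ll\dots\ll\ell_r$ so that each $\log\lambda_i$ has such an expression too. Write every convergent remainder as its limit plus a new small variable.

Declare each $\lambda_i$ tied, by exponentiating the expression for $\log\lambda_i$, and declare the other levels free. This defines a tower, a map $\Xi=(T,z)$ on it, and a real escaping lift of $a$. The functions $T_j$ and $e^{-\alpha T_j}$ lie in $\mathcal F$.

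If $i$ is the highest level occurring in $T_j$, then $\operatorname{Re}T_j\asymp x_i$ and $|T_j|^{1/2}=o(x_i)$. So Dulac germs can be pulled back by $\Xi$. The pullbacks lie in $\mathcal F$, by induction on the number of variables $T_j$ involved: apply (1) to one whose highest level is maximal.

Let $\Delta=\det DG$. Add a free top level $\Lambda$, taking values on the sequence much larger than $\ell_r$ and $\big|\log|\Delta(a)|\big|$. Apply Proposition 5, with $N=1$, to $\Delta$ and the components of $G$.

The components of $G$ vanish on the sequence, so they are not normal. They therefore become $O(e^{-\operatorname{Re}\Lambda})$. By the choice of $\Lambda$, the function $\Delta$ becomes normal with a monomial not involving $\Lambda$. Since $DG$ is bounded, Lemma 2 gives
$$d\Xi=(DG)^{-1}\,d(G\circ\Xi)=O(e^{-\operatorname{Re}\Lambda/2}).$$
By Proposition 3, the truncation of $T_1$ has zero differential. By Lemma 1 it is constant. Thus $T_1$ is bounded, a contradiction. ∎

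We use the following theorem of Lion [Lio], which rests on Wilkie's theorem of the complement [W].

> Let $\mathfrak F_n$ be algebras of real-analytic functions on $\mathbb R^n$, containing the affine functions. Suppose they are closed under affine substitutions, partial derivatives, and inversion of nowhere vanishing functions. If every system of $n$ functions in $\mathfrak F_n$ has finitely many nonsingular zeros, then these functions generate an o-minimal structure.

*Proof of Theorem B.* For a Dulac function $f$, obtain $\tilde f$ by substituting $T_j=R+v_j^2$ and $z_i=2\epsilon w_i/(1+w_i^2)$. This is analytic on a whole Euclidean space, and $f$ is definable from it.

Let $\mathfrak F_n$ consist of the quotients $p/q$, where $p$ and $q$ are polynomials in the coordinates and in functions $\tilde f\circ A$ with $A$ affine, and $q$ has no zero. The closure hypotheses hold.

Suppose a square system has infinitely many nonsingular zeros. Introduce the arguments of the Dulac functions as new unknowns, with their defining equations, and clear denominators. Choose a sequence of distinct zeros along which every unknown converges in $[-\infty,\infty]$. Keep the arguments $T_j$ that tend to infinity. Make every other unknown tend to $0$ by a translation or an inversion.

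Clear denominators again and multiply by $\prod e^{-T_j}$. We obtain a square system of Dulac germs, and the zeros are still nonsingular. This contradicts Proposition 6. ∎

## 4. Necks of complex length

Fix a small $\delta>0$ with $1/\delta\in\mathbb N$. Put
$$\mu=e^{-\delta T},\qquad\lambda=Te^{-\delta T},\qquad\Omega=\{\operatorname{Re}T>1,\ |\lambda|<\eta\}.$$
Here $\eta$ is small, so that $|\lambda|=\eta$ on $\partial\Omega$. The set $\Omega$ contains $S_K$ for large $K$.

Let $V$ be a ball in a complex Banach space. A Banach-valued map on $\Omega^k\times V$ is *admissible* if it is a uniform limit of polynomials in the $\mu_j,\lambda_j$ whose coefficients are bounded holomorphic maps on $V$. Such a map extends continuously to $T_j=\infty$, by setting $\mu_j=\lambda_j=0$.

If $f$ and $g$ are admissible and $g$ takes values in a smaller concentric ball of $V$, then $f(T,g)$ is admissible. Indeed, on the smaller ball $f$ is a uniform limit of polynomials in all its variables. So fixed points of admissible uniform contractions are admissible.

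**Lemma 7.** *(a) A scalar admissible function with $V\subset\mathbb C^m$, real at real points, restricts to a Dulac function on a smaller real box.*

*(b) Put $\nabla f(T)=f(T+2\pi i)-f(T)$. Let $f$ be Banach-valued and holomorphic on $\operatorname{Re}T>R_0$. Suppose that it is bounded where $|\lambda|\le1$ and that $\nabla^jf=0$ for some $j$. Then $f$ is a uniform limit of polynomials in $\mu,\lambda$ on $\{\operatorname{Re}T\ge R_0+1,\ |\lambda|\le1\}$.*

*Proof.* (a) Let $g$ be a polynomial in the ideal $(\mu,\lambda)^N$. Then $g/\lambda^N$ is bounded on $\Omega$, and the maximum principle gives
$$|g|\le(|\lambda|/\eta)^N\sup\nolimits_\Omega|g|.$$
This estimate persists on the uniform closure of the ideal. No nonzero polynomial of degree less than $N$ satisfies it as $T\to+\infty$. Those polynomials form a finite-dimensional space, so truncation to degree less than $N$ is bounded in the supremum norm.

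The truncation and its remainder estimate therefore pass to uniform limits. Apply them in $T_j$ with the other variables fixed. The coefficients are admissible, and induction on $k$ gives (1).

(b) The difference equation gives $f=\sum_{h<j}T^hg_h(e^{-T})$, with $g_h$ holomorphic on $0<|t|<e^{-R_0}$. For small $t$, put $Y=|t|^{-\delta}$. Choose $j$ solutions of $e^{-T}=t$ with $|T|\le Y$ and mutual distances comparable to $Y$. Lagrange interpolation at these points gives $g_h(t)=O(Y^{-h})$.

Thus $g_h(\mu^{1/\delta})=\mu^h\tilde g_h(\mu)$, with $\tilde g_h$ holomorphic on $|\mu|<e^{-\delta R_0}$. So $f=\sum_h\lambda^h\tilde g_h(\mu)$, and we expand each $\tilde g_h$ in its Taylor series. ∎

Let $J_0$ be the standard complex structure on $\mathbb R^{2n}$, and let $A=-J_0\partial_\theta$ on $S^1=\mathbb R/2\pi\mathbb Z$. Its spectrum is $\mathbb Z$. Denote its negative, zero and positive spectral projections by $\Pi_-,\Pi_0,\Pi_+$. We complexify all spaces; the new scalar $i$ is distinct from $J_0$.

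Let $Q(\theta,c,y)$ be a bounded matrix function, piecewise constant in $\theta$ and holomorphic in $(c,y)$ near $0$. Assume that it is real at real points and that $Q(\theta,c,0)=0$. On $[0,2T]\times S^1$, consider
$$\partial_su=Au+F(u),\qquad F(u)=Q(\theta,c,u)\,\partial_\theta u,\tag{5}$$
$$\Pi_-u(0)=\xi_-,\qquad\Pi_+u(2T)=\xi_+,\qquad\Pi_0u(T)=0.\tag{6}$$
Here $u\in W^{1,4}$ and $\xi_\pm\in\Pi_\pm W^{3/4,4}(S^1)$. For $T=\infty$ the domain is two half-cylinders, and the last condition is omitted. Let $d$ be the distance to the ends $s=0$ and $s=2T$, and put
$$\|u\|=\|e^{\delta d}u\|_{L^\infty}+\|e^{\delta d}\partial_\theta u\|_{L^4}.$$

**Proposition 8.** *There are $r_0,R_0>0$ such that the following hold for small $(c,\xi)$ and $T\in[R_0,\infty]$.*

*(a) Problem (5)–(6) has a unique solution $n_T$ with $\|n_T\|\le r_0$. It satisfies $\|e^{\delta d}n_T\|_{W^{1,4}}\le C\|\xi\|$. Uniqueness in this ball also holds when a fixed source term is added to (5).*

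*(b) The solution depends continuously on $(T,c,\xi)$. On each set $\{d\le\text{const}\}$ it converges to $n_\infty$ as $T\to\infty$, uniformly in $(c,\xi)$.*

*(c) Its restriction to the collars $\{d\le3\}$ extends to an admissible $W^{1,4}$-valued map of $(T,c,\xi)$.*

*Proof.* The linear problem $\partial_su-Au=f$, with conditions (6), has a unique solution $\mathcal G(f,\xi)$, and
$$\|e^{\delta d}u\|_{W^{1,4}}\le C\big(\|e^{\delta d}f\|_{L^4}+\|\xi\|\big)$$
uniformly in $T$. This is the standard neck estimate. On the nonzero modes, extend $f$ by zero, invert $\partial_s-A$ on the whole cylinder, and add $e^{sA}\xi_-+e^{(s-2T)A}\xi_+$. The weight is a perturbation of size $O(\delta)$. On the zero mode, integrate from the middle and use Young's inequality.

For small $u$ and $v$,
$$\|e^{2\delta d}(F(u)-F(v))\|_{L^4}\le C(\|u\|+\|v\|)\|u-v\|.\tag{7}$$
So $u\mapsto\mathcal G(F(u),\xi)$ is a contraction, which gives (a).

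Cutting off $n_T$ near the middle gives an approximate solution for $T=\infty$. Its error is $O(e^{-\delta T/2})$ in the weight $\delta/2$. The contraction estimate in that weight gives the convergence in (b). Continuity at finite $T$ follows from the next step.

*Complex length.* Fix a large real $R$. For $|\operatorname{Re}T-R|<1/2$, work on $[0,2R]\times S^1$ with the equation
$$\partial_su=\kappa\,(Au+F(u)),\qquad\kappa=1+(T-R)\mathbf 1_{[R-1,R+1]}.\tag{8}$$
For real $T$, this is (5) after a change of the variable $s$.

Let $B(s)=\int_0^s\operatorname{Im}\kappa$. On the two eigenspaces of $J_0$, the operator $e^{iBA}$ rotates $\theta$ by $\pm B$. It commutes with the spectral projections, and it preserves $\|\cdot\|$ and the norms of the data up to a fixed constant. Conjugating by it changes $\partial_s-\kappa A$ into $\partial_s-(\operatorname{Re}\kappa)A$.

Hence the linear problem for (8) has a solution operator $\mathcal G_T$, bounded into the norm $\|\cdot\|$ *uniformly in* $\operatorname{Im}T$. It is holomorphic in $T$, being the inverse of an affine family of operators on $W^{1,4}$.

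If $|\lambda|\le1$, then $|\kappa|e^{-\delta d}\le C$. The spare weight in (7) therefore makes $u\mapsto\mathcal G_T(\kappa F(u),\xi)$ a uniform contraction. Expand its fixed point as $\sum u_j$, with $u_j$ homogeneous of degree $j$ in $\xi$. On a smaller ball of data, $\|u_j\|\le C2^{-j}$ for $|\lambda|\le1$. By the equation, the same bound holds in $W^{1,4}$ on the collars. The terms satisfy
$$u_1=\mathcal G_T(0,\xi),\qquad u_j=\mathcal G_T(\kappa F_j,0),\tag{9}$$
where $F_j$ is the degree $j$ part of $F(u_1+\dots+u_{j-1})$.

This recursion makes sense for every $\operatorname{Im}T$. The collar restrictions $n_j$ of $u_j$ obtained from different $R$ agree for real $T$. They therefore patch to a holomorphic function on $\operatorname{Re}T>R_0$.

*Monodromy.* We claim that $\nabla^jn_j=0$. Let $P_M$ be the projection to Fourier modes of order at most $M$. In (9), replace $\xi$ by $P_M\xi$ and $F_j$ by $P_MF_j$.

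For real $T$, we are now solving finite-dimensional ordinary differential equations on $[0,2T]$. The eigenvalues are integers, and each integration starts at $0$, $T$ or $2T$. By induction, the $j$-th term is a finite sum of multiples of
$$s^aT^{a'}e^{ms+m'T},\qquad m,m'\in\mathbb Z,\quad a+a'\le j-1.$$
Indeed, each product in $F_j$ has at least two factors, so has polynomial degree at most $j-2$, and integration adds at most one.

On a collar, either $s$ or $2T-s$ is held fixed. There $\nabla^j$ kills these expressions and their holomorphic continuations. Since $P_M\to1$ strongly on $L^4$ and on the trace space, letting $M\to\infty$ proves the claim.

By Lemma 7(b), all the $n_j$ are admissible on a common domain. So is their uniformly convergent sum. ∎

## 5. Definable Kuranishi charts

Let $\Sigma_\sigma$ be a real-analytic family of nodal curves of constant topological type. Thus the normalizations are glued from discs and half-discs by holomorphic maps depending analytically on $\sigma$. Choose analytic families of coordinates $x_\nu,y_\nu$ on the branches at the $k$ nodes, real along the boundary at boundary nodes.

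For small $t_\nu\ge0$, replace $x_\nu y_\nu=0$ by $x_\nu y_\nu=t_\nu$. We call the result $\Sigma_{\sigma,t}$ a *plumbing family*. Twist angles at interior nodes are included in $\sigma$, by rotating $x_\nu$. With $t_\nu=e^{-2T_\nu}$ and $x_\nu=e^{-s-i\theta}$, each neck is $[0,2T_\nu]\times S^1$ or $[0,2T_\nu]\times[0,\pi]$.

Let $\mathcal U$ be the space of $(b,\sigma,t,u)$, where $u:\Sigma_{\sigma,t}\to X$ is $J_b$-holomorphic with boundary in $L$. Give it the topology of uniform convergence. We impose no stability condition and take no quotient. Embed $X$ analytically in a Euclidean space.

**Proposition 9.** *Let $h_0=(b_0,\sigma_0,0,u_0)\in\mathcal U$. Let $p_1,\dots,p_l$ be disjoint analytic sections of $\Sigma_\sigma$ avoiding the nodes, and put*
$$\iota=(b,\sigma,t,u(p_1),\dots,u(p_l)).$$

*(a) There are a compact definable set $Z$ and a continuous map from $Z$ onto an arbitrarily small neighborhood of $h_0$, such that $\iota$ is definable on $Z$.*

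*(b) The sections can be chosen, avoiding any given finite set, so that $\iota$ is injective near $h_0$.*

*Proof. Step 1: the domain.* We identify the normalizations so that the sections and the coordinates near the nodes are constant, and the complex structure $j_\sigma$ is an analytic $C^0$-valued function of $\sigma$.

To do so, start with a real-analytic trivialization. One is given by nearest-point projection after embedding the family of normalizations, or their doubles equivariantly, in Euclidean space. Near each special point, correct it by $w\mapsto w+\chi(w)(g_\sigma(w)-w)$. Here $\chi$ is a cutoff and $g_\sigma$ is the required analytic change of coordinate.

*Step 2: the necks.* Near the image of each node take an analytic chart of $X$, with $L=\mathbb R^n$ at a boundary node. Put $\varphi_{b,c}(y)=c+G(b,c)y$, where $G$ is analytic and $G^{-1}J_b(c)G=J_0$. At a boundary node take $c\in\mathbb R^n$ and $G|_{\mathbb R^n}=1$. In the chart $\varphi_{b,c}$, the Cauchy–Riemann equation is
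$$\mathcal R(y):=\partial_sy+J_{b,c}(y)\,\partial_\theta y=0.$$
This has the form (5), with parameters $(b,c)$ and $Q=J_0-J_{b,c}$.

On a strip, reflect by $y(s,-\theta)=\mathsf Cy(s,\theta)$, where $\mathsf C$ is reflection in $\mathbb R^n$. This gives (5) on a cylinder, with $Q(y)$ replaced by $-\mathsf CQ(\mathsf Cy)\mathsf C$ for $\theta<0$. By uniqueness, symmetric data give symmetric solutions. So Proposition 8 applies to strips as well.

Holomorphic necks with small image and bounded energy satisfy $|du|\le Ce^{-\delta_1d}$ for some $\delta_1>0$ ([FOOO, Lemma 2.4], [FO, Lemma 11.2]). Take $\delta<\delta_1$. Rescale $x_\nu$ and $y_\nu$ so that the necks begin far out. Then $C$ is as small as we wish, for all maps near $h_0$.

Given such a map, choose $c$ so that $\Pi_0\varphi_{b,c}^{-1}u(T)=0$. For a cylinder, $c$ is the mean of the middle circle. For a strip, the implicit function theorem gives such a $c$ within $O(Ce^{-\delta_1T})$ of the middle arc. For $T=\infty$, let $c$ be the value at the node. By Proposition 8(a), on each neck
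$$u=\varphi_{b,c}\circ n_T(b,c,\xi).\tag{10}$$
As the map tends to $h_0$, the data $(c,\xi)$ tend to those of $u_0$, by elliptic regularity.

*Step 3: an equation on a fixed space.* Remove the nodes from $\Sigma_{\sigma_0}$. Let $\mathcal B$ be the space of $W^{1,4}_{\rm loc}$ maps $v$ from this surface to $X$, with boundary in $L$, of the following form. On the two ends at each node, $v=c+\tilde v$, with a common constant $c$ and $e^{\delta d}\tilde v\in W^{1,4}$.

Composition with analytic maps is analytic on this Sobolev algebra. So $\mathcal B$ is a real-analytic Banach manifold near $u_0$, and $\bar\partial_{j_\sigma,J_b}$ is an analytic section of the bundle of weighted $L^4$ forms. Its linearization $D$ at $u_0$ is the usual Fredholm operator of a nodal map.

From $v$, read off $c$ and the boundary data $\xi$ of $\varphi_{b,c}^{-1}v$ at each node. Let $\chi$ be a cutoff equal to $1$ for $d\le1$ and to $0$ for $d\ge2$. On the ends put
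$$\hat n=n_\infty+\chi\,(n_T-n_\infty),\qquad\Theta(T,b,v)=\mathcal R(\hat n).$$
The term $\Theta$ is supported in $1\le d\le2$. By Proposition 8 it is admissible, and it tends uniformly to zero as $\eta\to0$. Consider the equation
$$\bar\partial_{j_\sigma,J_b}v=0\ \text{ off the ends},\qquad\mathcal R(\varphi_{b,c}^{-1}v)=\Theta(T,b,v)\ \text{ on the ends}.\tag{11}$$

If $v$ is a real solution near $u_0$, the uniqueness in Proposition 8(a) gives $\varphi_{b,c}^{-1}v=\hat n$ on the ends. This equals $n_T$ for $d\le1$. Replacing each pair of ends by the neck $n_T$ therefore gives an element of $\mathcal U$. It depends continuously on $(T,b,\sigma,v)$, including at $T_\nu=\infty$, by Proposition 8(a) and (b).

Conversely, take an element of $\mathcal U$ near $h_0$. Using (10), replace each neck by $\hat n$. This gives a solution of (11), which tends to $u_0$ in $\mathcal B$ as the element tends to $h_0$.

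*Step 4: finite-dimensional reduction.* In analytic local trivializations write $v=e+v'$, with $e\in\ker D$ and $v'$ in a complement. Project (11) to $\operatorname{im}D$. For small $\eta$, and for $(b,\sigma,e)$ in a small complex ball, a uniform contraction solves the projected equation for $v'$.

So $v'$ is admissible. So are the values $v(p_i)$ and the remaining finite-dimensional component of (11), the Kuranishi map $\mathfrak s(T,b,\sigma,e)$. By Lemma 7(a), $\mathfrak s$ and the $v(p_i)$ are Dulac functions.

Let $Z$ be the zero set of $\mathfrak s$ in a small closed box in the variables $(t,b,\sigma,e)$, with $t\ge0$ and $b\in P$. The values at $t_\nu=0$ are obtained by continuous extension, which preserves definability. This proves (a).

For (b), an element of $\ker D$ that vanishes off the ends vanishes everywhere, by unique continuation. So evaluation at suitable points $p_i$ off the ends is injective on $\ker D$. For fixed $(T,b,\sigma)$, the map $e\mapsto(v(p_i))_i$ is $C^1$-close to an affine map with this injective linear part. It is therefore injective on a small ball. ∎

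We use an injective $\iota$ to identify small compact neighborhoods of $h_0$ with definable sets. Applying (a) to the union of two disjoint systems of sections shows that they give the same definable structure. Any two systems can be compared with a third disjoint from both. In the same way, evaluation at any analytic section avoiding the nodes is definable.

## 6. Proof of Theorem A

Double a plumbing family if it has boundary, and complexify $(\sigma,t)$. This gives a proper flat holomorphic family of nodal curves. A divisor of sections meeting every component is relatively ample, so locally the family embeds in $\mathbb{CP}^N\times\text{base}$. Over a small closed box, the original family is thus a compact subanalytic set, and its local coordinates are definable.

**Lemma 10.** *The universal map $(h,q)\mapsto u_h(q)$ is definable over a neighborhood of $h_0$.*

*Proof.* By compactness it suffices to work near each point $q_0$ of the central fiber. Choose the sections defining $\iota$ away from $q_0$.

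If $q_0$ is a smooth interior point, add the coordinate of a moving point to the parameters $\sigma$. Evaluation at this section is definable.

If $q_0$ is a smooth boundary point, let $x$ be a local half-plane coordinate. Attach a disc, with half-plane coordinate $w$, at a moving boundary point $\zeta$, and plumb by $x=\zeta+t'w$. Extend $u_0$ by a constant. For $t'>0$ the curve is unchanged. For $t'=0$, a nearby map has zero area on the new disc and is constant there. So the new space $\mathcal U$ consists locally of the triples $(h,\zeta,t')$, and the old sections still give an injective $\iota$. Evaluation at $w=i$ is definable, and it equals $u_h(\zeta+it')$.

If $q_0$ is a node, insert a constant sphere or disc with coordinate $w$, plumbed by $x=t'w$ and $y=t''/w$. The new space consists locally of the $(h,t',t'')$ with $t't''=t_\nu$. By the first two cases, the map is definable along the compact circle or arc $|w|=1$. These points cover a neighborhood of the node in the original family: take $t'=|x|$ and $t''=|y|$. ∎

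Now take a stable map. Stabilize its domain by extra marked points, and write the universal deformation as a plumbing family. The map is represented in $\mathcal U$ by a compact torus of points, one for each choice of twist angles. By the definition of the Gromov topology [FO, Liu], every small neighborhood of this torus maps continuously onto a neighborhood in $\overline{\mathcal M}$.

By compactness, we obtain a continuous surjection $Z\to\overline{\mathcal M}$, where $Z$ is a finite disjoint union of compact definable sets. Over $Z$, the curves $\Sigma_z\subset\mathbb{CP}^N$, their marked points and the maps $u_z$ form definable families.

Let $E\subset Z\times Z$ be the relation of having the same image. It is closed, since $\overline{\mathcal M}$ is Hausdorff. We show that it is definable.

An isomorphism $\Sigma_z\to\Sigma_{z'}$, doubled if necessary, has as its graph an algebraic curve of bounded degree in $\mathbb{CP}^N\times\mathbb{CP}^N$. Curves of bounded degree form a semialgebraic family. Conversely, a homeomorphism whose graph lies in such a curve is holomorphic off a finite set, hence is an isomorphism.

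Thus $(z,z')\in E$ exactly when $b(z)=b(z')$ and some curve of this family meets $\Sigma_z\times\Sigma_{z'}$ in the graph of a homeomorphism $g$ that respects the marked points and satisfies $u_{z'}\circ g=u_z$. This is a first-order condition.

In an o-minimal structure, the quotient of a compact definable set by a closed definable equivalence relation is a compact definable set, with continuous definable quotient map [vdD, Chapter 10]. By Theorem B this applies to $Z/E$. The continuous bijection $Z/E\to\overline{\mathcal M}$ is a homeomorphism.

The projection to $P$ and the evaluation maps are definable on $Z$. So are the strata, which are determined by which $t_\nu$ vanish. All of them descend to $Z/E$. ∎

Applying the same argument to the union of two covers shows that the definable structure on $\overline{\mathcal M}$ is independent of all choices.

## 7. Two examples

Let $Y$ be a compact Kähler manifold and $C$ an elliptic curve with flat coordinate $w$. Let $\alpha$ be a small $(0,1)$-form on $Y$, possibly depending on $w$. Give $Y\times C$ the tame almost complex structure whose $(1,0)$-forms are spanned by those of $Y$ and by $dw-\alpha$. A map $(v,w)$ is pseudoholomorphic exactly when $v$ is holomorphic and $\bar\partial w=v^*\alpha$.

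**Analyticity cannot be dropped.** Let $Y$ be an elliptic curve with coordinate $\zeta$, and let $\alpha=f(w)\,d\bar\zeta$ with $f\ge0$ smooth. The unmarked genus one stable maps in the class $[Y\times\mathrm{pt}]$ are graphs of null-homotopic solutions of $\partial_{\bar\zeta}w=f(w)$. Integrating gives $f(w)=0$, so $w$ is constant. The moduli space is $f^{-1}(0)$, which can be any closed subset of $C$.

**Logarithms occur.** Let $Y=\mathbb{CP}^1\times\mathbb{CP}^1$, with the real-analytic form
$$\alpha=\frac{\epsilon\,\bar x\,d\bar y}{(1+|x|^2)(1+|y|^2)^2}.$$
Over the conic $xy=t$, the solution $w$ is a function of $r=|x|^2$, and
$$w|_{x=\infty}-w|_{x=0}=-\epsilon\bar t\int_0^\infty\frac{r\,dr}{(1+r)(r+|t|^2)^2}=\epsilon\bar t\,\frac{\log|t|^2+1-|t|^2}{(1-|t|^2)^2}.$$
With marked points $x=0,\infty,1,t$, the parameter $t$ is the Deligne–Mumford coordinate. The evaluation map is thus neither $C^1$ nor subanalytic in this coordinate. This is the kind of non-smoothness anticipated in the introduction of [FOOO]. It shows that subanalytic sets cannot replace $\mathbb R_{\mathcal D}$ in Theorem A.
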